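\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\J}{\mathbf J}
\newcommand{\e}{\varepsilon}

\begin{document}
\sloppy

\begin{center}
{\bf \Large Integrable natural systems and magnetic geodesic flows on flat tori}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{quote}
\noindent{\bf Abstract.} {\small We consider a particle on a flat 2-torus, either in a real-analytic potential or in a real-analytic exact magnetic field. Suppose that on uncountably many energy levels above the critical one the flow has a non-constant real-analytic, or merely meromorphic, first integral. We prove that the potential is then a sum of functions of two orthogonal coordinates, and the magnetic field is a function of one coordinate. For smooth potentials we prove, in all degrees, the conjecture that an additional integral polynomial in momenta implies one of degree at most two. We also extend the latter result to flat tori of any dimension.}

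\medskip

\noindent{\bf Key words:} natural system, magnetic geodesic flow, analytic first integral, rational integral, polynomial integral, resonance, separation of variables.
\end{quote}

\section{Introduction}

Let $\mathbb T^2=\mathbb R^2/\Gamma$ be a flat torus with Euclidean coordinates $q=(x,y)$. A particle in the potential $V(q)$ and the magnetic field $\Omega(q)\,dx\wedge dy$ moves according to the equations
$$
\dot q=p,\qquad \dot p_1=-V_x+\Omega p_2,\qquad \dot p_2=-V_y-\Omega p_1. \eqno(1.1)
$$
They are Hamiltonian, with $H=\frac12|p|^2+V$ and $\{p_1,p_2\}=\Omega$. The system is integrable if it has a first integral functionally independent of $H$. For $\Omega=0$ it is called a natural system, and for $V=0$ a magnetic geodesic flow. The field is exact if $\Omega$ has zero mean. Two integrable cases are classical.

\begin{example}
If $\Omega=0$ and $V=v_1(x)+v_2(y)$ in some orthonormal coordinates, then $F=\frac12p_1^2+v_1(x)$ is an integral.
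\end{example}

\begin{example}
If $V=0$ and $\Omega=a'(x)$ with a periodic function $a$, then $F=p_2+a(x)$ is an integral.
\end{example}

A well-known conjecture says that Example 1 contains every natural system on a flat 2-torus with an additional integral polynomial in momenta. Kozlov and Treshchev \cite{KT} proved this, in any dimension, when $V$ is a trigonometric polynomial. For general potentials the conjecture has been verified degree by degree: see Bialy \cite{B} and Denisova and Kozlov \cite{DK} for degree 3, Denisova, Kozlov and Treschev \cite{DKT} for degree 4, and Mironov \cite{M} for degree 5 and analytic $V$. The state of the problem is discussed in \cite{T}, \cite{K}.

For magnetic flows the polynomial case is understood. In a non-zero field, a polynomial integral with analytic coefficients at all energy levels forces a linear one, for any metric on the torus (\cite{ABM}, \cite{T}, \cite{AV}, \cite{AVS}). At a single level, and for non-flat metrics, there are further examples, both global \cite{ABM} and local. Agapov, Potashnikov and Shubin \cite{APS} constructed local examples with quadratic and with rational integrals.

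Much less is known about non-polynomial integrals. Rational integrals of natural systems on the torus were considered in \cite{A}. For general analytic integrals the question resembles the Birkhoff conjecture on billiards. The rigidity results known to us either concern trigonometric polynomials \cite{KT} or treat deformations of integrable systems (\cite{H}, \cite{AMS}).

We settle this question for natural systems and for exact magnetic fields on a flat torus. If an analytic potential or field is not as in Example 1 or 2, then \emph{on all but countably many energy levels above the critical value every real-analytic or meromorphic first integral is constant} (Theorem 2). In particular, rational integrals of any degree give no new cases. We also prove the polynomial conjecture for smooth potentials in all degrees (Theorem 3) and all dimensions (Theorem 4).

Section 2 introduces formal integrals with finitely many resonances and states the result about them from which everything else follows (Theorem 1). Its proof takes three sections. In Section 3 we show that the potential or field is either entire or has complex poles. These two possibilities are excluded in Sections 4 and 5. Analytic and rational integrals are treated in Section 6, and polynomial ones in Section 7.

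\section{Formal integrals}

We treat two cases together. In case (P) we have $\Omega=0$ and put $U=V$. In case (M) we have $V=0$ and put $U=\Omega$. The function $U$ is real and smooth, and has zero mean:
$$
U=\sum_{k\in\Gamma^*\setminus\{0\}}U_ke^{ik\cdot q},\qquad \Gamma^*=\{k:\ k\cdot\Gamma\subset2\pi\mathbb Z\}.
$$
Its spectrum is the set of $k$ with $U_k\ne0$. We say that $U$ \emph{splits} if any two vectors of the spectrum are parallel or orthogonal in case (P), and parallel in case (M). These are exactly Examples 1 and 2.

Replace $U$ by $\e U$. After rescaling momenta and time, the level $H=\frac12$ of the new system is the level $H=h$ of the old one, where $\e=(2h)^{-1}$ in case (P) and $\e=(2h)^{-1/2}$ in case (M). Differentiation along the new flow is the operator
$$
L=p\cdot\partial_q-\e Q,\qquad Q=\sum_kU_ke^{ik\cdot q}Q_k, \eqno(2.1)
$$
where $Q_k=ik\cdot\partial_p$ in case (P) and $Q_k=\partial_\varphi=p_1\partial_{p_2}-p_2\partial_{p_1}$ in case (M).

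A vector-valued formal series $\J=\sum_{r\ge0}\e^r\J_r(q,p)$ with $\J_0=p$ is a \emph{formal integral} if $L\J=0$. In terms of Fourier coefficients this means
$$
i(m\cdot p)\,\J_{r,m}=(Q\J_{r-1})_m,\qquad m\in\Gamma^*,\quad r\ge1. \eqno(2.2)
$$
We require $\J_r$ to be homogeneous in $p$, of degree $1-2r$ in case (P) and $1-r$ in case (M). The formal integral has \emph{finite type} if there is one homogeneous polynomial $D(p)\not\equiv0$ such that every $\J_r$ is a polynomial in $p$ with coefficients in $C^\infty(\mathbb T^2)$, divided by a power of $D$.

Given such an integral, we call $m\in\Gamma^*\setminus\{0\}$ \emph{resonant} if $m\cdot p$ divides $D$. The resonant vectors lie on finitely many lines through the origin. For non-resonant $m\ne 0$ the right-hand side of (2.2) vanishes when $m\cdot p=0$. Taking $r=1$, we see that the spectrum of $U$ consists of resonant vectors.

For fixed $r$, the components of all the $\J_{r,m}$ lie in one finite-dimensional space $E_r$ of rational functions whose denominator is a power of $D$. For polynomials $P$ of a fixed degree, compactness of the unit circle gives
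$$
\|(m\cdot p)P\|\ge c\,|m|\,\|P\| \eqno(2.3)
$$
in any norm. So equation (2.2) produces no small denominators. Here and below $c$ and $C$ denote non-zero constants which may change from line to line.

\begin{theorem}
If a formal integral of finite type exists, then $U$ splits.
\end{theorem}

In Sections 3--5 we assume that such an integral exists and that $U$ does not split, and we derive a contradiction.

\section{The key inequality}

Let $\Lambda$ be one of the finitely many lines through the origin which meet the spectrum. Rotate the coordinates so that $\Lambda$ is the first axis. Then $U$ is periodic in $y$, and
$$
U=v(x)+W(x,y),\qquad W=\sum_{n\ne0}W_n(x)e^{iny}.
$$
The frequencies of $v$ lie in $\Lambda\cap\Gamma^*=\omega\mathbb Z$. Each $W_n$ is a finite sum of exponentials $e^{iax}$, with at most one from each line, and their frequencies differ by multiples of $\omega$. Define $w_n$ and a periodic function $u$ with zero mean by
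$$
u'=v,\quad w_n=W_n'\quad\text{in case (P)},\qquad u''=v,\quad w_n=W_n\quad\text{in case (M)}.
$$
Since $U$ does not split, \emph{for every $\Lambda$ some $w_n$ is not identically zero.}

\begin{lemma}
Let $m=(\nu,n)\in\Gamma^*$ be non-resonant, $n\ne0$. Then the coefficient of $e^{i\nu x}$ in $uw_n$ satisfies
$$
|(uw_n)_\nu|\le C|m|^2\sum_{k+l=m,\ k,l\notin\Lambda}|U_k||U_l|. \eqno(3.1)
$$
\end{lemma}

\begin{proof}
Put $p^\perp=(-p_2,p_1)$. By (2.2), for $l\ne0$,
$$
\J_{1,l}=\frac{U_l\,l}{l\cdot p}\quad\text{in case (P)},\qquad \J_{1,l}=\frac{U_l\,p^\perp}{i\,l\cdot p}\quad\text{in case (M)}. \eqno(3.2)
$$
Let $p$ be a unit vector orthogonal to $m$. Since $U_m=0$, equation (2.2) with $r=2$ gives $\sum_{k+l=m}U_kQ_k\J_{1,l}=0$ at $p$, where $k,l$ run over the spectrum. Here $k\cdot p=-l\cdot p\ne0$. Symmetrize in $k,l$, and in case (M) take the component along $p^\perp$. After cancelling the factor $m$, respectively $m\cdot p^\perp$, we get
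$$
\sum_{k+l=m}\frac{B(k,l)\,U_kU_l}{(k\cdot p)^2}=0,
$$
where $B=k\cdot l$ in case (P) and $B=1$ in case (M). This is the usual second-order condition of perturbation theory (compare \cite{KT}, \cite{DK}).

The terms with $k\in\Lambda$ or $l\in\Lambda$ add up to $\pm2(uw_n)_\nu/p_1^2$. In every term $k$ and $l$ lie on different lines of a finite family. Therefore $|k|,|l|\le C|m|$ and $|k\cdot p|=|k\wedge l|/|m|\ge c>0$. This gives (3.1).
\end{proof}

\begin{lemma}
The function $U$ is real-analytic.
\end{lemma}

\begin{proof}
Consider the weights $e_A(\kappa)=(1+|\kappa|)^A\exp(\delta\min(|\kappa|,T))$ and the norms $|f|_A=\sum|f_\kappa|e_A(\kappa)$. They are finite for smooth $f$. For fixed $\zeta\in\mathbb C$ and smooth $f$ with frequencies in $\omega\mathbb Z$,
$$
|f|_A\le C\,|(e^{i\omega x}-\zeta)f|_{A+1}, \eqno(3.3)
$$
uniformly in $T$ and in small $\delta\ge0$. Indeed, for $|\zeta|\ne1$ the weight is submultiplicative and the coefficients of $(e^{i\omega x}-\zeta)^{-1}$ decay exponentially. For $|\zeta|=1$ put $g=(e^{i\omega x}-\zeta)f$. Then $|f_\kappa|$ is bounded both by $\sum_{\kappa'>\kappa}|g_{\kappa'}|$ and by $\sum_{\kappa'\le\kappa}|g_{\kappa'}|$. Use the first bound for $\kappa\ge0$ and the second for $\kappa<0$.

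For each $\Lambda$ fix $n$ with $w_n\not\equiv0$. Up to a factor $e^{iax}$, the function $w_n$ is a polynomial in $e^{i\omega x}$. Apply (3.3) to each of its linear factors, and then (3.1), which covers all but finitely many $\nu$. Summing over $\Lambda$, we obtain
$$
X:=|U|_A\le C+C\sum|U_k||U_l|\,e_{A+A_0}(k+l),
$$
where $A_0$ does not depend on $A$. The sum is over pairs $k,l\notin\Lambda$ of the spectrum whose second coordinates add up to $n$, for one of the chosen $(\Lambda,n)$. For such pairs $C^{-1}\le|k|/|l|\le C$. Hence, with $A=A_0+1$,
$$
e_{A+A_0}(k+l)\le C\,e_A(k)e_A(l)/|l|.
$$
Let $T_0$ be large and $\delta\le1/T_0$. The terms with $|l|\le T_0$ have bounded exponential factors, so
$$
X\le C_1+C_1X^2/T_0.
$$
Here $C_1$ is independent of $T,T_0,\delta$, and we may assume $C_1\ge X|_{\delta=0}$. If $T_0>4C_1^2$, the value $X=2C_1$ is impossible. Since $X$ is continuous in $\delta$, we have $X<2C_1$ at $\delta=1/T_0$. It remains to let $T\to\infty$.
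\end{proof}

Let $\sigma\in(0,\infty]$ be the supremum of those $t$ for which $\sum|U_k|e^{t|k|}<\infty$.

\begin{lemma}
If $\sigma<\infty$, then for a suitable $\Lambda$ there is a strip $|\mathrm{Im}\,x|<\sigma'$ with $\sigma'>\sigma$ in which $W$ is holomorphic in $x$ and $u$ is meromorphic. Moreover, $u$ has poles $x_0,\bar x_0$ with $|\mathrm{Im}\,x_0|=\sigma$.
\end{lemma}

\begin{proof}
Choose $\Lambda$ so that $\sum_{k\in\Lambda}|U_k|e^{t|k|}$ diverges for all $t>\sigma$. There is $\vartheta\in(0,1)$ such that $|l_1|\le\vartheta|l|$ for all $l=(l_1,l_2)$ in the spectrum of $W$. Put $\sigma'=\sigma/\vartheta$. Then $\sum_{l\notin\Lambda}|l|^j|U_l|e^{t|l_1|}<\infty$ for all $j$ and all $t<\sigma'$. So $W$ is holomorphic in the strip, and by (3.1) so is $uw_n$. Taking $w_n\not\equiv0$, we see that $u$ is meromorphic there. By the choice of $\Lambda$, the periodic function $u$ is not holomorphic in any strip $|\mathrm{Im}\,x|<t$ with $t>\sigma$. Since $u$ is real, it has the required pair of poles.
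\end{proof}

\section{Poles}

Suppose that $\sigma<\infty$, and take $\Lambda$ and $x_0$ from Lemma 3. We shall prove that the system is symmetric with respect to the complex line $x=x_0$. This is a classical counterpart of the locus conditions for Schr\"odinger operators (see \cite{CFV}).

\medskip
\noindent{\it Expansion at the pole.} Let $\mathcal M$ be the algebra of smooth functions, periodic in $y$ and holomorphic in $x$ for $|\mathrm{Im}\,x|<\sigma$, with the following property: near $x_0$ they are polynomials in $(x-x_0)^{-1}$ and $\log(x-x_0)$ whose coefficients are smooth in $y$ and holomorphic in a disc around $x_0$. This algebra contains $U$. It is closed under differentiation and under the average $\langle\cdot\rangle$ in $y$. It is also closed under inverting $\partial_y$ on functions of zero average, and under integrating functions of $x$ alone.

The coefficients of every $\J_r$ belong to $\mathcal M$. To see this, put $p_1=1$ and expand at $p_2=\infty$:
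$$
\J_r=\sum_{\beta\le\beta_0}\mathbf j_\beta\,p_2^\beta,\qquad Q\J_{r-1}=\sum_\beta\rho_\beta\,p_2^\beta,\qquad \partial_y\mathbf j_{\beta-1}+\partial_x\mathbf j_\beta=\rho_\beta.
$$
By induction on $r$ we have $\rho_\beta\in\mathcal M$. Averaging shows that $\langle\mathbf j_\beta\rangle\in\mathcal M$, and descending induction on $\beta$ gives $\mathbf j_\beta\in\mathcal M$. The coefficients of the numerator of $\J_r$ are finite linear combinations of the $\mathbf j_\beta$.

Move $x_0$ to the origin and replace functions by their expansions. Let $\mathcal R$ be the algebra of series $Z=\sum_{r\ge0}\e^rZ_r$ in which each $Z_r$ is a finite sum of products
$$
\psi(p)\sum_{i\ge i_0}\ \sum_{j=0}^{j_0}f_{ij}(y)\,x^i\log^jx,
$$
with $\psi$ homogeneous rational and $f_{ij}$ smooth and periodic. Complex values are allowed. We call $Z$ \emph{normalized} if for each $r\ge1$ the coefficient of $x^0\log^0x$ in $Z_r$ has zero average in $y$. Take the second component of $\J$ and subtract from it suitable series $\e^r\psi_r(\J)$, successively for $r=1,2,\dots$. We obtain a normalized element $J=p_2+O(\e)$ of $\mathcal R$ with $LJ=0$.

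In case (P) put $\Phi=V$ and $\eta=\e$. In case (M) put $\eta=\e p_2$, and let $\Phi$ be the Laurent series with $\Phi_x=-\Omega$ and no $x^0$ term. In both cases $\Phi$ has the same polar part as $\pm u'$. Hence
$$
\Phi=\sum_{a\ge-b}\Phi_a(y)x^a,\qquad b\ge2,\quad \Phi_{-b}=g\ne0,\quad\Phi_{-1}=0,
$$
and $\Phi_a$ is constant for $a<0$. For $n\neq0$, the coefficient of $e^{iny}$ in $\Phi_x$ is $\pm w_n$. The operator (2.1) becomes
$$
L=p_1\partial_x+p_2\partial_y-\eta\Phi_x\partial_{p_1}+S\partial_{p_2},
$$
where $S=-\e\Phi_y$ in case (P) and $S=\e p_1\Phi_x$ in case (M).

\medskip
\noindent{\it Weights.} Expand all rational functions of $p$ in powers of $p_1/p_2$. Give $x$ weight $1$ and $p_2$ weight $-1$, and give $y$, $p_1$, $\log x$ weight $0$. Choose the weight of $\e$ so that $\eta$ has weight $b$. In each $Z_r$ the powers of $x$ are bounded below and those of $p_2$ are bounded above. This gives the following finiteness property.

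\smallskip
(F) \emph{For each power of $\e$ the weights are bounded below, and only finitely many monomials in $x,\log x,p_1,p_2$ have a given weight.}
\smallskip

The part of $L$ of lowest weight is
$$
L_0=\partial_t+p_2\partial_y,\qquad \partial_t:=p_1\partial_x+bg\eta\,x^{-b-1}\partial_{p_1}.
$$
It lowers the weight by one, while $L-L_0$ does not lower it. The operator $\partial_t$ is the time derivative for one-dimensional motion with energy $E=\frac12p_1^2+\eta gx^{-b}$.

\begin{lemma}
Let $Z\in\mathcal R$ be normalized with $Z_0=0$. Suppose that $LZ=\rho+\dots$, where $\rho$ has weight $\lambda$ and the dots denote terms of higher weight. Then $Z=Z^0+\dots$, where $Z^0$ has weight $\lambda+1$ and is the unique normalized solution of $L_0Z^0=\rho$ which satisfies {\rm(F)} and vanishes at $\e=0$.

Suppose in addition that, for some $n\ne0$, the coefficient of $e^{iny}$ in $\rho$ is $\sum_{j=0}^m\rho_j\,(inp_2)^{-j}$ with $\rho_j\in\mathbb C[\eta,p_1,x,x^{-1}]$. Then
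$$
f=\sum_{j=0}^m(-\partial_t)^{m-j}\rho_j \eqno(4.1)
$$
is annihilated by a power of $\partial_t$.
\end{lemma}

\begin{proof}
The operator $p\cdot\partial_q$ lowers the weight by one and is injective on finite normalized sums of monomials. For a non-zero harmonic in $y$ this is seen from the highest power of $p_2$, and for the zero harmonic it follows from the normalization. The operator $\e Q$ lowers the weight by at most one. Since $p\cdot\partial_qZ_r=(LZ)_r+QZ_{r-1}$, the first assertion follows by induction on $r$.

Write the coefficient of $e^{iny}$ in $Z^0$ as $\sum_{j\in\mathbb Z}z_j\,(inp_2)^{-j-1}$, where the $z_j$ are power series in $\eta$ whose coefficients do not involve $p_2$. Then $z_j+\partial_tz_{j-1}=\rho_j$, with $\rho_j=0$ outside $0\le j\le m$. By (F), the order of $z_j$ in $\eta$ tends to infinity as $|j|\to\infty$. Hence $z_j=0$ for $j<0$, and $z_{m+j}=(-\partial_t)^jf$ for $j\ge0$.

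For large $j$ the polynomial $\partial_t^jf$ has negative weight, so it contains only negative powers of $x$. If it were non-zero, its lowest term in $\eta$ would survive all powers of $p_1\partial_x$. The order of $z_j$ in $\eta$ would then stay bounded as $j\to\infty$, which is impossible.
\end{proof}

\begin{lemma}
The series $\Phi$ is even in $x$.
\end{lemma}

\begin{proof}
In case (M) put $I=p_2-\e\Phi$. In case (P) let $I(y,p_2)=p_2+O(\e)$ be the normalized formal integral for the potential $\e\Phi_0(y)$. It is obtained from the series $(p_2^2+2\e\Phi_0)^{1/2}$ by subtracting functions of this series, as above. In both cases $Y=J-I$ is normalized, and
$$
LY=\eta\,(\Phi-\Phi_0)_y\,\partial_{p_2}I. \eqno(4.2)
$$
The factor $\partial_{p_2}I$ does not depend on $x,p_1$ and equals $1$ plus terms of positive weight. Let $s\ge1$ be the least index for which $\Phi_s$ is not constant. It exists because some $w_n\not\equiv0$. The right-hand side of (4.2) begins with $\eta x^s\Phi_s'$.

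\smallskip
{\it Step 1: $b=2$ and $s$ is even.} By Lemma 4 with $m=0$, a power of $\partial_t$ annihilates $x^s$. So $x^s$ is a polynomial in $t$ along every complex trajectory of $\partial_t$. Fix $\eta\ne0$, $E\ne0$ and take the trajectory
$$
t=\int_0^x\frac{\xi^{b/2}\,d\xi}{\sqrt{2E\xi^b-2\eta g}}.
$$
Along it $x^s=c\,t^{2s/(b+2)}\big(1+c't^{2b/(b+2)}+\dots\big)$ with $cc'\ne0$. Both exponents must be integers, which proves the claim.

Now $\partial_t^2x^2=4E$, so $\partial_t^{s+1}x^s=0$. By Lemma 4 the leading part of $Y$ has weight $s+3$ and equals
$$
Y^0=\eta\sum_{j=0}^s\big((-\partial_t)^jx^s\big)\,(p_2\partial_y)^{-j-1}\Phi_s'. \eqno(4.3)
$$

\smallskip
{\it Step 2: there are no odd terms.} Let a tilde denote the substitution $(x,p_1)\mapsto(-x,-p_1)$, with the symbol $\log x$ left unchanged. It takes $L$ to the operator $\tilde L$ built from $\tilde\Phi$. Since $b=2$, the leading part of $\tilde L$ is again $L_0$. Put $\Psi=\Phi-\tilde\Phi$ and $Z=Y-\tilde Y$. By (4.2),
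$$
\tilde LZ=\eta\Psi_y\,\partial_{p_2}I+\eta\Psi_x\,\partial_{p_1}Y+(\tilde S-S)\,\partial_{p_2}Y. \eqno(4.4)
$$
Suppose that $\Psi\ne0$. Let $a\ge1$ be the least odd index with $\Phi_a\ne0$. Let $a'\le\infty$ be the least odd index for which $\Phi_{a'}$ is not constant. Then $a'\ge a$, and $a'\ge s+1$ because $s$ is even. The first two terms of (4.4) begin with
$$
2\eta x^{a'}\Phi_{a'}'\quad\text{and}\quad 2a\eta\,\Phi_ax^{a-1}\partial_{p_1}Y^0,
$$
of weights $a'+2$ and $a+s+4$. The third term has weight greater than $a+s+4$. Whenever the second term contributes to the leading part of (4.4), we have $a'>a$, so $\Phi_a$ is constant. By (4.3), Lemma 4 applies to $\tilde L$ with $m=s+1$.

If $a'\le a+s+2$, choose a harmonic $n\ne0$ present in $\Phi_{a'}$. Then (4.1) gives
$$
f=c\,\eta\,(p_1\partial_x)^{s+1}x^{a'}+O(\eta^2)\ne0.
$$
If $a'>a+s+2$, choose a harmonic $n\ne0$ present in $\Phi_s$. Then
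$$
f=c\,\eta^2\sum_{j=0}^s(p_1\partial_x)^{s-j}\Big(x^{a-1}\partial_{p_1}(p_1\partial_x)^jx^s\Big)+O(\eta^3).
$$
Every summand is a non-negative multiple of $p_1^{s-1}x^{a-1}$, and the last one is a positive multiple. So again $f\ne0$.

In both cases $\tilde f=-f$. The operator $\partial_t$ commutes with the tilde, so the last non-zero function in the sequence $f,\partial_tf,\partial_t^2f,\dots$ is an odd integral of $\partial_t$. For $\eta E\ne0$ the complex energy curve $(xp_1)^2=2Ex^2-2\eta g$, $x\ne0$, is connected and invariant under $(x,p_1)\mapsto(-x,-p_1)$. An odd integral therefore vanishes on all these curves, a contradiction.
\end{proof}

Return to the original coordinate $x$. By Lemma 5, each $w_n$ is odd with respect to $x_0$, and likewise with respect to $\bar x_0$. Hence it has the period $4i\sigma$. A finite sum of exponentials with real frequencies and an imaginary period is constant, and an odd constant is zero. Thus all $w_n$ vanish, contrary to our assumption. We conclude that $\sigma=\infty$.

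\section{Entire functions}

Let $\sigma=\infty$. We shall find a complex line on which $U$ is close to a single exponential $U_ke^{ik\cdot q}$. Then we follow the harmonics $l+rk$, as Kozlov and Treshchev \cite{KT} did for trigonometric polynomials.

For large $t$ choose $k$ in the spectrum so as to maximize $|U_k|\exp(t|k|-\sqrt{|k|})$. We let $t\to\infty$ and pass to subsequences freely. We may assume that $k$ stays on one ray of one line $\Lambda$, so that $k=(N,0)$ with $N>0$. If the spectrum is infinite, then $N\to\infty$. If it is finite, then $k$ is eventually one of its longest vectors. Put
$$
R=t-\frac1{2\sqrt N},\qquad \mu=|U_k|e^{RN}.
$$
The choice of $k$ is equivalent to the inequalities
$$
|U_m|e^{R|m|}\le\mu\exp\Big(-\frac{(\sqrt{|m|}-\sqrt N)^2}{2\sqrt N}\Big),\qquad m\in\Gamma^*. \eqno(5.1)
$$
We write $A\lesssim B$ if $A\le C(1+N)^CB$ with $C$ independent of $t$. We write $A\ll B$ if $(1+N)^jA/B\to0$ for every $j$. The maximum which defines $k$ equals $\mu e^{-\sqrt N/2}$ and tends to infinity. Hence $1\ll\mu^\delta$ for every $\delta>0$.

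We use the submultiplicative norm $\|f\|=\sum|f_m|e^{Rm_1}$, for functions of $q$ or of $x$ alone. By (5.1), $\|\nabla U\|\lesssim\mu$. For fixed $\delta\in(0,\frac12]$, let $u^\sharp$ and $v^\sharp$ be the parts of $u$ and $v$ with frequencies in the window $|\kappa-N|\le\delta N$. Then
$$
\|u-u^\sharp\|+\|(v-v^\sharp)'\|\ll\mu. \eqno(5.2)
$$
Indeed, negative frequencies contribute $O(1)$. For positive ones use (5.1) if $N\to\infty$. If the spectrum is finite, use $R\to\infty$ and the fact that $N$ is the largest frequency.

Next choose $l=(a,n)\notin\Lambda$ so as to maximize $|U_l|e^{Ra}$, and let $\mu_1$ be the maximum. The spectrum is symmetric, so $a\ge0$ and $\mu_1\ge c>0$. In case (P) some vector of the spectrum outside $\Lambda$ is not orthogonal to $\Lambda$, so $\mu_1\to\infty$ and $a>0$. We may assume that $l$ stays on one line.

As in Lemma 3, $|m_1|\le\vartheta|m|$ on the spectrum of $W$, with $\vartheta\in(0,1)$. For these $m$, (5.1) gives
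$$
|U_m|e^{Rm_1}\le C\mu^\vartheta\qquad\text{and}\qquad |U_m|e^{Rm_1}\le Ce^{RN-(1-\vartheta)R|m|}.
$$
By the second bound, the terms with $|m|\ge2N/(1-\vartheta)$ have sum $o(1)$, even after multiplication by $|m|^2$. There are $O(N)$ other terms. Therefore
$$
\mu_1\ll\mu,\qquad |l|\le CN,\qquad \sum_{m\notin\Lambda}|m|^2|U_m|e^{Rm_1}\lesssim\mu_1. \eqno(5.3)
$$

\begin{lemma}
Along a subsequence, $l/N\to(\alpha,\beta)$, where $\beta\ne0$ and $\alpha\ge0$, with $\alpha>0$ in case {\rm(P)}. Moreover,
$$
\|\nabla(U-U_ke^{iNx})\|\ll\mu. \eqno(5.4)
$$
\end{lemma}

\begin{proof}
Call a frequency $\nu$ resonant if the vector $(\nu,n)$ is resonant. These frequencies include those of $w_n$, and they lie in $n\mathcal K$ for a fixed finite set $\mathcal K$. By (3.1) and (5.3), the non-resonant part of $uw_n$ has norm $\lesssim\mu_1^2$. Together with (5.2), this gives
$$
\|\text{non-resonant part of }u^\sharp w_n\|\ll\mu\mu_1. \eqno(5.5)
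$$
On the other hand, the term of $u^\sharp$ with frequency $N$ has norm $\gtrsim\mu$, and the term of $w_n$ with frequency $a$ has norm $\gtrsim\mu_1$.

Suppose that $n/N\to0$, and take $\delta=\frac12$. Then all frequencies of $u^\sharp w_n$ are eventually non-resonant, so $\|u^\sharp w_n\|\ll\mu\mu_1$. Choose a point $z$ with $\mathrm{Im}\,z=-R$ and $|u^\sharp(z)|\gtrsim\mu$. All frequencies involved are $O(N)$. So for each fixed $j$ we have $|(u^\sharp)^{(j)}(z)|\lesssim\mu$ and $|(u^\sharp w_n)^{(j)}(z)|\ll\mu\mu_1$. By the Leibniz rule and induction, $|w_n^{(j)}(z)|\ll\mu_1$.

The function $w_n$ has a bounded number of frequencies, which are $O(N)$ and at least $\omega$ apart. Their Vandermonde matrix therefore has an inverse with entries $\lesssim1$. Hence every term of $w_n$ has norm $\ll\mu_1$, a contradiction. In view of (5.3), this proves the first assertion.

Now fix $\delta$ so small that distinct points of $n\mathcal K$ are more than $2\delta N$ apart. For $\kappa$ in the window, the coefficient of $u^\sharp w_n$ at the frequency $a+\kappa$ is then the single product $u_\kappa(w_n)_a$. At most one of these frequencies is resonant, and by (5.5) it must be $a+N$. Applying (5.5) to the others, we get $\|u^\sharp-u_Ne^{iNx}\|\ll\mu$. With (5.2) and (5.3), this proves (5.4).
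\end{proof}

\begin{proof}[End of the proof of Theorem 1]
Let $J_r$ be the second component of $\J_r$. Extend $\|\cdot\|$ to these functions by choosing norms in the spaces $E_r$. By (3.2), the coefficients $J_{1,m}$ with $m\in\Lambda\setminus\{0\}$ vanish in case (P) and do not depend on $p$ in case (M). They do not contribute to $QJ_1$, so we remove them from $J_1$. Then $\|J_1\|\lesssim\mu_1$. The means $J_{r,0}$ do not depend on $t$, so (2.2) and (2.3) give by induction
$$
\|J_r\|\lesssim\mu^{r-1}\mu_1. \eqno(5.6)
$$

Put $X=\partial_{p_1}$, $\chi=1$ in case (P), and $X=\partial_\varphi$, $\chi=iN$ in case (M). Define
$$
g_r=\frac{\chi^r\,J_{r,\,l+(r-1)k}}{U_k^{r-1}U_l}\in E_r.
$$
Consider (2.2) for $J_{r+1}$ and $m=l+rk$. By (5.4) and (5.6), replacing $Q$ by $U_ke^{iNx}Q_k$ changes $QJ_r$ by a function of norm $\ll\mu^r\mu_1$. Since $|U_k^rU_l|e^{R(a+rN)}=\mu^r\mu_1$, we obtain
$$
\frac{(l+rk)\cdot p}{N}\,g_{r+1}=Xg_r+o(1).
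$$
By (3.2), (2.3) and induction, each $g_r$ converges to some $G_r\in E_r$. With $\lambda_j=(\alpha+j)p_1+\beta p_2$, the limits satisfy
$$
G_{r+1}=\frac{XG_r}{\lambda_r},\qquad G_1=\frac{\beta}{\lambda_0}\ \text{ in case (P)},\qquad G_1=\frac{p_1}{\lambda_0}\ \text{ in case (M)}.
$$
Thus $XG_1=-\alpha\beta/\lambda_0^2$ in case (P) and $XG_1=-\beta|p|^2/\lambda_0^2$ in case (M).

Assume that $\beta>0$; the other sign reduces to this one by $p_2\mapsto-p_2$. Fix $r\ge1$, and let $p^*$ be the unit vector with $\lambda_r(p^*)=0$ and $p_1^*<0$. Then $\lambda_j(p^*)>0$ for $0\le j<r$. In case (P), all derivatives $(-X)^i\lambda_j^{-1}$ are positive at $p^*$, because $\alpha>0$. In case (M), let $\theta_j$ be the polar angle of $(\alpha+j,\beta)$, so that $\frac\pi2\ge\theta_0>\theta_1>\dots>0$. On the unit circle $\lambda_j^{-1}$ is a positive multiple of $\sec(\varphi-\theta_j)$. At $p^*$ we have $\varphi-\theta_j=\frac\pi2+\theta_r-\theta_j\in(0,\frac\pi2)$, and all derivatives of the secant are positive on this interval.

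In both cases the Leibniz rule expresses $XG_r(p^*)$ as a sum of non-zero terms of one sign. So $G_{r+1}$ has a pole at $p^*$, and therefore $D(p^*)=0$. The directions $p^*$ are different for different $r$, hence $D\equiv0$. This contradiction proves Theorem 1.
\end{proof}

\section{Analytic and rational integrals}

In this section $U\not\equiv0$ is real-analytic. The critical energy is $h_*=\max V$ in case (P). In case (M) it is Ma\~n\'e's value $h_*=\frac12\inf\max|A|^2$, the infimum being taken over analytic 1-forms with $dA=\Omega\,dx\wedge dy$. By the Maupertuis principle, the orbits of (2.1) on the level $H=\frac12$ are, up to parametrization, the geodesics of
$$
\sqrt{1-2\e V}\,|\dot q|\quad\text{in case (P)},\qquad |\dot q|+\e A(\dot q)\quad\text{in case (M)}.
$$
These are analytic Finsler metrics for $\e$ in the interval $\mathcal I=[0,\e_0)$, where $\e_0^{-1}=2\max V$, respectively $\e_0^{-1}=\max|A|$.

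Let $\gamma\in\Gamma$ be primitive. A shortest closed curve in the class $\gamma$ is called a \emph{$\gamma$-minimal geodesic}. We use the following theorem of Morse and Hedlund. See \cite{Ba} for Riemannian metrics, and \cite{S}, \cite[Theorem 3.1]{KS} for non-reversible Finsler metrics.

\smallskip
\emph{Distinct $\gamma$-minimal geodesics on a 2-torus are disjoint, and their lifts to $\mathbb R^2$ minimize length between any two of their points. If they do not cover the torus, then some non-closed orbit of the geodesic flow is asymptotic to one of them.}
\smallskip

Let $Z_\gamma$ be the set of $\e\in\mathcal I$ for which the $\gamma$-minimal geodesics cover the torus. The next dichotomy is analogous to a theorem of Arnaud, Massetti and Sorrentino \cite{AMS} on twist maps.

\begin{lemma}
Either $Z_\gamma=\mathcal I$ or $Z_\gamma$ is at most countable.
\end{lemma}

\begin{proof}
A limit of $\gamma$-minimal geodesics is $\gamma$-minimal, so $Z_\gamma$ is closed in $\mathcal I$. Let $\e_*\in\mathcal I$ be an accumulation point of $Z_\gamma$. For $\e=\e_*$ exactly one $\gamma$-minimal geodesic passes through each point $q$, and it depends continuously on $q$. The points $q$ and $q+\gamma$ are not conjugate along its lift.

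The implicit function theorem gives a locally unique family of geodesics $c_{q,\e}$ from $q$ to $q+\gamma$. It is analytic in $q\in\mathbb T^2$ and in $\e$ from an interval $\mathcal I_*\subset\mathcal I$ which is a neighbourhood of $\e_*$. By compactness, after shrinking $\mathcal I_*$, every $\gamma$-minimal geodesic with $\e\in\mathcal I_*$ which passes through $q$ coincides with $c_{q,\e}$.

The difference between the final and initial velocities of $c_{q,\e}$ is analytic in $\e$ and vanishes on $Z_\gamma\cap\mathcal I_*$. So it vanishes identically, and all $c_{q,\e}$ are closed geodesics. By the first variation formula their length does not depend on $q$. For each $\e$ one of them is $\gamma$-minimal, hence all are, and $\mathcal I_*\subset Z_\gamma$. Thus the set of accumulation points of $Z_\gamma$ is open and closed in $\mathcal I$.
\end{proof}

A function on an energy level is called \emph{meromorphic} if locally it is a quotient of real-analytic functions.

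\begin{lemma}
Let $\e\in\mathcal I$. If the flow on the level $H=\frac12$ has a non-constant meromorphic integral, then $\e\in Z_\gamma$ for all but finitely many primitive $\gamma$.
\end{lemma}

\begin{proof}
In a small flow box the integral is a non-constant function $f=f_1/f_2$ on a transversal disc, with $f_1,f_2$ analytic. Divide the form $f_2df_1-f_1df_2$ by the greatest common divisor of its coefficients. After shrinking the disc, the resulting form has no zeros except possibly at the centre. Cover the compact energy level by finitely many such boxes. We claim that a closed orbit which passes through none of the centres has no other orbit asymptotic to it.

Let this orbit meet one of the discs at $\xi$. Near $\xi$ the function $f$ depends only on one analytic coordinate $z$, with $z(\xi)=0$. We may choose $z$ so that $f-f(\xi)$ or $1/f$ equals $\pm z^j$ with $j\ge1$. The return map $T$ then preserves $z$ up to sign. It also preserves an area form, which we write as $dz\wedge dz'$. Hence $T^2(z,z')=(z,z'+\tau(z))$ with $\tau(0)=0$. A point whose forward or backward iterates tend to $\xi$ has $z=0$. It is thus fixed by $T^2$ and equals $\xi$. This proves the claim.

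So only finitely many closed orbits have asymptotic orbits. By the Morse--Hedlund theorem, each $\gamma$ with $\e\notin Z_\gamma$ provides such an orbit in the class $\gamma$.
\end{proof}

\begin{lemma}
If $Z_\gamma=\mathcal I$ for all but finitely many primitive $\gamma$, then a formal integral of finite type exists.
\end{lemma}

\begin{proof}
Let $D$ be the product of the linear forms $p\wedge\gamma$ over the exceptional $\gamma$. Suppose that $\J_0,\dots,\J_{r-1}$ have been constructed. Write $Q\J_{r-1}=P(q,p)/D^j$ with a vector $P$ of homogeneous polynomials. Then
$$
L(\J_0+\dots+\e^{r-1}\J_{r-1})=-\e^rP/D^j.
$$
Let $D(\gamma)\ne0$. As $\e\to0$, the $\gamma$-minimal geodesic through $q$ converges, together with its velocity, to the straight segment from $q$ to $q+\gamma$. As in Poincar\'e's method, integrate the last identity over this closed orbit, divide by $\e^r$ and pass to the limit:
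$$
\int_0^1P(q+t\gamma,\gamma)\,dt=0\quad\text{for all }q.
$$
Thus $P_m(\gamma)=0$ whenever $m\cdot\gamma=0$ and $D(\gamma)\ne0$. It follows that $P_0\equiv0$, and that $m\cdot p$ divides $DP_m$ for every $m\ne0$. Put
$$
\J_r=D^{-j-1}\sum_{m\ne0}\frac{DP_m}{i\,m\cdot p}\,e^{im\cdot q}.
$$
By (2.3) the sum is a polynomial in $p$ with smooth coefficients, and (2.2) holds.
\end{proof}

We can now prove the main result.

\begin{theorem}
Consider on a flat 2-torus either a natural system with a real-analytic potential or a magnetic geodesic flow with a real-analytic exact field. The following conditions are equivalent.

{\rm(a)} For uncountably many $h>h_*$ the flow on $\{H=h\}$ has a non-constant meromorphic first integral.

{\rm(b)} There is a first integral on $T^*\mathbb T^2$, functionally independent of $H$, which is real-analytic or is a quotient of real-analytic functions.

{\rm(c)} In suitable orthonormal coordinates $V=v_1(x)+v_2(y)$, respectively $\Omega=\Omega(x)$.
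\end{theorem}

\begin{proof}
Examples 1 and 2 show that (c) implies (b). Let $F$ be as in (b). At some point with $H>h_*$ its denominator is non-zero and $dF\wedge dH\ne0$. So $F$ restricts to a non-constant meromorphic function on all nearby levels, which gives (a).

Assume (a), with $U\not\equiv0$. In case (M) choose $A$ so that uncountably many of the given levels lie above $\frac12\max|A|^2$. Then in both cases the hypothesis of Lemma 8 holds for uncountably many $\e\in\mathcal I$. By Lemma 7, one of these values lies in none of the sets $Z_\gamma$ different from $\mathcal I$. Lemma 8 for this value shows that $Z_\gamma=\mathcal I$ for all but finitely many $\gamma$. Now Lemma 9 and Theorem 1 give (c).
\end{proof}

\begin{remark}
In {\rm(a)} the integrals on different levels need not be related. Condition {\rm(b)} includes all integrals rational in momenta with analytic coefficients, whatever the degrees of the numerator and denominator.
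\end{remark}

\section{Polynomial integrals}

For polynomial integrals it is enough to assume that the potential and the coefficients are smooth.

\begin{theorem}
Let $V\in C^\infty(\mathbb T^2)$. Suppose that the natural system has a first integral which is polynomial in momenta, of any degree, and is not a polynomial in $H$. Then $V=v_1(x)+v_2(y)$ in suitable orthonormal coordinates. In particular, there is an additional integral of degree at most two.
\end{theorem}

\begin{proof}
Take such an integral $F$ of least degree $N$, with homogeneous parts $F_j$. Since $p\cdot\partial_qF_N=0$, the polynomial $F_N$ has constant coefficients. It is not a multiple of $|p|^N$, for otherwise we could lower the degree by subtracting a multiple of a power of $H$. Hence $D=\partial_\varphi F_N\not\equiv0$. This polynomial is the Jacobian of the map $p\mapsto(\frac12|p|^2,F_N(p))$. Consider the equations
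$$
\tfrac12\,\J\cdot\J=\tfrac12|p|^2+\e V,\qquad F_N(\J)=\sum_{r\ge0}\e^rF_{N-2r}.
$$
By Cramer's rule they determine, order by order, a series $\J=p+O(\e)$ with homogeneous terms whose denominators are powers of $D$. Both right-hand sides are annihilated by $L$. Since the Jacobian matrix is invertible, $L\J=0$. So $\J$ is a formal integral of finite type, and Theorem 1 applies.
\end{proof}

\begin{theorem}
Let $V$ be a smooth function on a flat torus $\mathbb R^d/\Gamma$, $d\ge2$. The system with Hamiltonian $\frac12|p|^2+V$ has $d$ functionally independent first integrals polynomial in momenta if and only if $V=v_1(q_1)+\dots+v_d(q_d)$ in suitable orthonormal coordinates.
\end{theorem}

\begin{proof}
For a potential of this form the functions $\frac12p_j^2+v_j(q_j)$ are such integrals. If $V$ is not of this form, its spectrum contains two vectors which are neither parallel nor orthogonal. Let $\Pi$ be the plane they span. Write $q=(q',q'')$ and $p=(p',p'')$ according to the decomposition $\Pi\oplus\Pi^\perp$. The part $V_\Pi$ of the Fourier series of $V$ with frequencies in $\Pi$ is a smooth potential on a flat 2-torus, and it does not split. Put $H_\Pi=\frac12|p'|^2+V_\Pi$.

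Let $F$ be a polynomial integral. Denote by $F^{(i)}$ its part of degree $i$ in $p''$, and let $j$ be the highest such degree. Then
$$
p''\cdot\partial_{q''}F^{(j)}=0,\qquad p''\cdot\partial_{q''}F^{(j-1)}+\big(p'\cdot\partial_{q'}-\partial_{q'}V\cdot\partial_{p'}\big)F^{(j)}=0.
$$
By the first equation, all frequencies of $F^{(j)}$ lie in $\Pi$. Keeping only the frequencies in $\Pi$ in the second, we see that the coefficients of $F^{(j)}$, as a polynomial in $p''$, are integrals of $H_\Pi$. By Theorem 3, $F^{(j)}$ is a polynomial in the $d-1$ functions $p''$ and $H_\Pi$.

Filtering by the degree in $p''$, we conclude that the space of integrals of degree at most $N$ has dimension $O(N^{d-1})$. But the monomials in $d$ functionally independent integrals are linearly independent, and at least $cN^d$ of them have degree at most $N$, with $c>0$. So such integrals do not exist.
\end{proof}

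\section{Conclusion}

On a flat 2-torus, Examples 1 and 2 exhaust the analytic natural systems and exact magnetic geodesic flows with an additional analytic or rational integral. Every other such system can have a non-constant meromorphic integral on at most countably many energy levels above the critical value. For polynomial integrals of natural systems the classification holds for smooth potentials and in all dimensions.

Our arguments use a flat metric and a whole family of energy levels. They do not cover a single level, non-flat metrics, or magnetic fields with non-zero flux. Nor do they cover a potential and a magnetic field acting together, where further quadratic integrals are known \cite{DGRW}.

\end{document}
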